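\documentclass[11pt, reqno]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\Fm}{{\mathfrak m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title[Lagrangian fibrations and Kodaira's bound]
{Lagrangian fibrations, Hitchin systems, and Kodaira's multiplicity bound in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the multiplicities of the singular fibers of a holomorphic Lagrangian fibration are bounded in terms of the dimension alone. Over a general point of a locus of codimension $c$, each component of the fiber has multiplicity at most $D_c^c$, and each point has multiplicity at most $(2D_c)^c$, where $D_c$ is the largest integer $d$ with $\varphi(d)\leq 2c$. For $c=1$ we recover the bound $6$ of Kodaira and Hwang--Oguiso. For Hitchin systems we obtain a sharp bound, attained in the nilpotent cone only by the moduli space of bundles. The parabolic Higgs moduli spaces of type $\tilde{E}_8$ show that the general bound is asymptotically optimal on a logarithmic scale.
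\end{abstract}
\baselineskip=14.5pt
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Lagrangian fibrations}
Let $X$ be a complex manifold of dimension $2n$ with a holomorphic symplectic form $\sigma$, and let $B$ be a connected complex manifold of dimension $n$. A \emph{Lagrangian fibration} is a surjective, locally projective morphism
\[
f: X \rightarrow B
\]
with connected fibers, whose general fiber is Lagrangian. Neither $X$ nor $B$ is assumed to be compact. The main examples are Hitchin systems and fibrations of compact hyper-K\"ahler manifolds over $\BP^n$.\footnote{The latter are locally projective by \cite{Ca}. For the theorem that the base of a Lagrangian fibration of a projective hyper-K\"ahler manifold is always $\BP^n$, see \cite{OAI, Kim2}.}

The smooth fibers of $f$ are abelian varieties. By \cite{Ma1}, every scheme-theoretic fiber $X_b$ has dimension $n$, so it is a local complete intersection. We write
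\[
[X_b] = \sum_\Lambda m_\Lambda [\Lambda],
\]
where $\Lambda$ runs through the irreducible components, and we denote by $\mult_x X_b$ the Hilbert--Samuel multiplicity of $X_b$ at a point $x$.

When $n=1$, Kodaira's classification \cite{Ko} gives $m_\Lambda \leq 6$ and $\mult_x X_b \leq 11$. Both values occur in the fiber whose dual graph is $\tilde{E}_8$. For arbitrary $n$, the fibers over general points of the discriminant divisor were classified by Matsushita \cite{Ma2} (for $n=2$) and by Hwang--Oguiso \cite{HO1, HO2}, and the bound $6$ persists. No classification is available in higher codimension, where the fibers include the global nilpotent cones of all Hitchin systems.

\subsection{Multiplicities of singular fibers}
Our main result extends Kodaira's bound to all fibers. Let $\varphi$ be Euler's function, and set
\[
D_c = \max\{d \geq 1 : \varphi(d) \leq 2c\}.
\]
Thus $D_1=6$, $D_2=12$, $D_3=18$, $D_4=30$, and $D_c = O(c\log\log c)$.

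\begin{thm}\label{main}
Let $f: X\to B$ be a Lagrangian fibration, and let $Z \subset B$ be an irreducible closed analytic subset of codimension $c\geq 1$. For $b$ in a dense open subset of $Z$, every component $\Lambda$ and every point $x$ of $X_b$ satisfy
\[
m_\Lambda \leq D_c^{\,c}, \qquad \mult_x X_b \leq (2D_c)^c.
\]
In particular, every fiber of $f$ satisfies these bounds with $c=n$.
\end{thm}

The bounds do not involve the polarization, the singularities of the discriminant, or even $n$ once $c$ is fixed. The symplectic form is essential: for flat genus one fibrations on nonsingular threefolds with trivial canonical bundle, the multiplicities are unbounded (Remark \ref{CY}).

We deduce Theorem \ref{main} from a bound in terms of monodromy. We call local coordinates
\[
(u,z) = (u_1,\dots,u_c,z_1,\dots,z_{n-c})
\]
centered at $b$ \emph{transverse} if $z\circ f$ is a submersion along $X_b$. This condition is empty when $c=n$.

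\begin{thm}\label{mono}
Let $(u,z)$ be transverse coordinates at $b$. Assume that, for general $\lambda \in \BC^c$, the eigenvalues of the monodromy of $R^1f_\ast\BQ$ around $t=0$ on the line $(u,z)=(t\lambda,0)$ have order at most $d$. Then
\[
m_\Lambda \leq d^{\,c}, \qquad \mult_x X_b \leq (2d)^c
\]
for every component $\Lambda$ and every point $x$ of $X_b$. In particular, $X_b$ is reduced if this monodromy is unipotent. The assumption always holds with $d=D_c$.
\end{thm}

The proof controls other invariants of the fibers as well.

\begin{cor}\label{consequences}
For every Lagrangian fibration with $\dim X=2n$ and every $b\in B$, the following statements hold:
\begin{enumerate}
\item[(i)] Over a neighborhood of $b$, there is a nonsingular multisection of $f$ of degree at most $D_n^n$.
\item[(ii)] At most $(2D_n)^n$ local branches of $X_b$ pass through any point.
\item[(iii)] The $nD_n$-th power of the nilradical of $\CO_{X_b}$ is zero.
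\item[(iv)] The log canonical threshold of $X_b \subset X$ is at least $n/(2D_n)$.
\end{enumerate}
\end{cor}

In Section \ref{singular} we treat singular total spaces and bases. We show there that only finitely many quotient singularities occur on the base in each dimension.

\subsection{Hitchin systems}
We call an algebraic Lagrangian fibration $f: X\to \BC^n$ \emph{conical} if $X$ is quasi-projective and carries a $\BC^\ast$-action satisfying
\[
f_i(t\cdot x) = t^{a_i}f_i(x), \qquad t^\ast\sigma = t^w\sigma
\]
for positive integers $a_1,\dots,a_n,w$. In this case we find a sharp bound.

\begin{thm}\label{conical}
Let $f: X\to \BC^n$ be a conical Lagrangian fibration. Every component $\Lambda$ and every point $x$ of every fiber $X_b$ satisfy
\begin{equation}\label{conicalbound}
m_\Lambda \leq \prod_{i=1}^n \frac{a_i}{w}, \qquad \mult_x X_b \leq 2^n\prod_{i=1}^n \frac{a_i}{w}.
\end{equation}
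A component of the central fiber $X_0$ attains the first bound if and only if it is fixed pointwise by $\BC^\ast$. There is at most one such component.
\end{thm}

Let $C$ be a nonsingular projective curve of genus $g\geq 2$. Let $G$ be $\mathrm{GL}_r$ or a semisimple group, and let $d_1,\dots,d_r$ be the degrees of its basic invariant polynomials. We consider the Hitchin map on the moduli space of semistable $G$-Higgs bundles on $C$ of a fixed topological type. Its central fiber is the nilpotent cone. Recall that a stable Higgs bundle is \emph{regularly stable} if its automorphism group is the center of $G$. For $\mathrm{GL}_r$ and degree prime to $r$, every point of the moduli space has this property.

\begin{cor}\label{Higgs}
Every component $\Lambda$ of the nilpotent cone which contains a regularly stable Higgs bundle satisfies
\[
m_\Lambda \leq \prod_{j=1}^r d_j^{\,(2d_j-1)(g-1)}.
\]
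Equality holds if and only if $\Lambda$ is the moduli space of semistable $G$-bundles.
\end{cor}

\subsection{Hilbert schemes of points on elliptic surfaces}\label{five}
Our starting point was the work of Shen and Zhang \cite{SZ} on Gr\"ochenig's five families of parabolic Higgs moduli spaces \cite{Gr}. Let $\Gamma$ be a group of automorphisms of an elliptic curve $E$, of order $1$, $2$, $3$, $4$, or $6$. Let $M_1$ be the minimal resolution of $T^\ast E/\Gamma$. The five families are the Hitchin systems
\[
\pi_n: M_n = M_1^{[n]} \rightarrow \BC^n,
\]
labeled by $\tilde{A}_0$, $\tilde{D}_4$, $\tilde{E}_6$, $\tilde{E}_7$, and $\tilde{E}_8$.

Shen and Zhang proved the $P=W$ conjecture for these spaces. That conjecture has since been established in much greater generality \cite{MS, HMMS, Su}. It describes the cohomology of the Hitchin map, but not the scheme structure of its fibers. For this second problem the five families are again a test case: the $\tilde{E}_8$ surface attains Kodaira's bound, and its Hilbert schemes are close to extremal in every dimension.

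Let $\mu_n$ be the largest multiplicity of a component of a fiber among all Lagrangian fibrations with $\dim X=2n$.

\begin{cor}\label{growth}
The largest multiplicity of a component of a fiber of $\pi_n$ is $|\Gamma|^n\, n!$. Hence
\[
6^n\, n! \leq \mu_n \leq D_n^{\,n}, \qquad \lim_{n\to\infty}\frac{\log \mu_n}{n\log n} = 1.
\]
\end{cor}

We do not determine $\mu_n$ for any $n\geq 2$; for instance, we only obtain $72\leq \mu_2\leq 144$. Nor do we classify the fibers.

\subsection{Relation to other work}
The codimension one theory of \cite{Ma2, HO1, HO2} has been extended by Kim \cite{Kim1}. Compact hyper-K\"ahler manifolds have no multiple fibers in codimension one \cite{KOS, KV}, although they can have them in higher codimension \cite{He}. We are not aware of an earlier bound for the multiplicities of an arbitrary Lagrangian fibration in any codimension $c\geq 2$.

The multiplicities in the nilpotent cone were computed in rank two by Hitchin \cite{Hi}. Hausel and Hitchin \cite{HH} computed them for the components containing a very stable Higgs bundle, including the moduli space of bundles. Bai and Fang \cite{BF} proved non-reducedness results, and describe the general problem as wide open. The new content of Corollary \ref{Higgs} is the strict inequality for all the other components, with no assumption of very stability. Minets and \v{Z}ivanovi\'c \cite{MZ} computed all the multiplicities in the central fiber of $\pi_n$, and the value $|\Gamma|^n n!$ is a case of their formula.

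Several of our ingredients have known origins. In the scale invariant case, Argyres--Martone \cite{AM} and Caorsi--Cecotti \cite{CC} used monodromy and Euler's function to bound the ratios $a_i/w$. The $L^2$ argument of Proposition \ref{exponent} is of the kind used by Fujita \cite{Fu}. The Hamiltonian flows of Proposition \ref{invariants} are used as in the proofs of $\delta$-regularity \cite{AF, dCKS}. Lemma \ref{Loj} is a weighted form of a classical argument on \L ojasiewicz exponents \cite{LT, Pl}.

The new step is contained in Propositions \ref{nearcomponent} and \ref{nearpoint}. If the periods of $\sigma$ along an arc through $b$ vanish to order $e$, then the nearby fibers must approach each component of $X_b$ to order at least $e$. A component of high multiplicity would force them to approach it slowly.

\subsection{Conventions}
We work with complex analytic spaces, and we shrink $B$ around $b$ whenever necessary. We write $\Delta$ for a small disc with coordinate $t$, and $\Delta^\ast=\Delta\smallsetminus\{0\}$. The order $\ord$ of a vector-valued germ is the least order of vanishing of its entries. ``Almost every'' refers to the Lebesgue measure. The integral closure of an ideal $J$ is denoted by $\overline{J}$.

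\section{Periods along arcs}

\subsection{The setting}\label{setting}
In order to include singular moduli spaces, we work under weaker assumptions than in the introduction. Let $f: X\to B$ be a surjective projective morphism between reduced complex spaces of pure dimensions $2n$ and $n$, and let $b\in B$. We assume the following:
\begin{enumerate}
\item[(a)] A nonsingular Zariski open subset $X^s\subset X$ carries a holomorphic symplectic form $\sigma$.
\item[(b)] There is a nonsingular dense Zariski open subset $B^\circ\subset B$ with $f^{-1}(B^\circ)\subset X^s$, over which $f$ is a submersion with connected Lagrangian fibers.
\item[(c)] The set $X_b\cap X^s$ has pure dimension $n$.
\end{enumerate}
The fibers over $B^\circ$ are abelian varieties by the Liouville--Arnold theorem. For a Lagrangian fibration as in the introduction, we take $X^s=X$, and $B^\circ$ is the set of regular values.

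After shrinking $B$, we embed $X$ in a product $\BC^k\times \BP^l$ and let $\omega$ be the restriction of the standard K\"ahler form. It defines an integral polarization on the fibers over $B^\circ$.

\subsection{The exponent of an arc}
An \emph{arc} is a nonconstant holomorphic map $\gamma:\Delta\to B$ with
\[
\gamma(0)=b, \qquad \gamma(\Delta^\ast)\subset B^\circ\smallsetminus\{b\}.
\]
Let $Y^\ast=X\times_B\Delta^\ast$, with fibers $Y_t=X_{\gamma(t)}$. We define
\[
\alpha_t = (\iota_\eta\sigma)|_{Y_t} \in H^0(Y_t,\Omega^1),
\]
where $\eta$ is a local lift to $Y^\ast$ of the vector field $t\,\partial/\partial t$. Since $Y_t$ is Lagrangian, the form $\alpha_t$ is independent of the lift, and the pullback of $\sigma$ to $Y^\ast$ is $\frac{dt}{t}\wedge\alpha_t$. Since $\sigma$ is nondegenerate, $\alpha_t$ is nonzero whenever $\gamma'(t)\neq 0$.

Let $p(t)\in\BC^{2n}$ be the vector of periods of $\alpha_t$ on a multivalued flat basis of $H_1(Y_t,\BQ)$. It is a holomorphic function of $\log t$. We make all estimates in the sector $0\leq \arg t\leq 2\pi$, and define the \emph{exponent} of $\gamma$ to be
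\[
e(\gamma) = \sup\{\rho : |p(t)| = O(|t|^\rho) \text{ as } t\to 0\}.
\]

For a closed $(1,1)$-form $\kappa$ on $Y^\ast$ which is positive on the fibers, we set
\begin{equation}\label{norm}
\|\alpha_t\|^2_\kappa = \int_{Y_t} i\,\alpha_t\wedge\overline{\alpha}_t\wedge\kappa^{n-1}.
\end{equation}
The integrand is nonnegative at every point.

\begin{lemma}\label{upper}
For any such $\kappa$ and any $\rho<e(\gamma)$, we have $\|\alpha_t\|_\kappa=O(|t|^\rho)$.
\end{lemma}

\begin{proof}
The class of $\kappa|_{Y_t}$ is flat. Hence (\ref{norm}) is a Hermitian form in $p(t)$ with constant coefficients.
\end{proof}

\subsection{Exponents and monodromy}
Let $T_\gamma$ be the monodromy of $H^1(Y_t,\BQ)$ around $t=0$. Its eigenvalues are roots of unity by the monodromy theorem. Since $T_\gamma$ is rational, they form a set closed under inversion.

\begin{prop}\label{exponent}
Assume that $\sigma$ extends holomorphically to a resolution $\widetilde{X}\to X$ which is an isomorphism over $X^s$. Then $e(\gamma)$ is a positive rational number, and $\exp(2\pi i\, e(\gamma))$ is an eigenvalue of $T_\gamma$. In particular, if the eigenvalues of $T_\gamma$ have order at most $d$, then
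\[
e(\gamma)\geq 1/d.
\]
\end{prop}

\begin{proof}
By Fubini's theorem, for small $\epsilon>0$ we have
\[
\int_{0<|t|<\epsilon} \|\alpha_t\|_\omega^2\,\frac{i\,dt\wedge d\bar t}{|t|^2} = \int_{Y^\ast\cap\{|t|<\epsilon\}}\sigma\wedge\overline{\sigma}\wedge\omega^{n-1}.
\]
The right-hand side is finite. Indeed, the integrand is a smooth form on $\widetilde{X}\times\Delta$, and the closure of $Y^\ast$ in this manifold is an analytic set proper over $\Delta$.

By Schmid's norm estimate \cite[Theorem 6.6]{Sch} in weight one, the square of the Hodge norm of a flat section of $H_1(Y_t)$ is $O(|\log|t||)$. Therefore
\[
|p(t)|^2\leq C\,\big|\log|t|\big|\cdot\|\alpha_t\|_\omega^2,
\]
and we obtain
\begin{equation}\label{L2}
\int_{0<|t|<\epsilon}\frac{|p(t)|^2}{\big|\log|t|\big|}\,\frac{i\,dt\wedge d\bar t}{|t|^2}<\infty.
\end{equation}

Decomposing $\BC^{2n}$ into the generalized eigenspaces of the monodromy of $p$, we write
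\[
p(t)=\sum_{\theta\in\BQ\cap[0,1)} t^\theta\exp(N\log t)\,q_\theta(t).
\]
Here $N$ is nilpotent and preserves these spaces, and $q_\theta$ is a single-valued holomorphic function on $\Delta^\ast$ with values in the generalized eigenspace for $\exp(2\pi i\theta)$. The matrices $\exp(\pm N\log t)$ grow at most like a power of $|\log|t||$. So (\ref{L2}) implies that the Laurent series of each $q_\theta$ has no negative terms.

Suppose that $q_0(0)\neq 0$. Then $\exp(N\log t)q_0(0)$ is a nonzero polynomial in $\log t$, and $|p(t)|$ is bounded below as $t\to 0$. This contradicts (\ref{L2}), because $\int_0^\epsilon dr/(r|\log r|)$ diverges. We conclude that
\[
e(\gamma)=\min_{q_\theta\neq 0}\,(\theta+\ord q_\theta)>0,
\]
and the assertions follow.
\end{proof}

Since $T_\gamma$ is a rational matrix of size $2n$, an eigenvalue of order $d$ satisfies $\varphi(d)\leq 2n$. Under the assumption of Proposition \ref{exponent}, we thus have
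\begin{equation}\label{Dn}
e(\gamma)\geq 1/D_n.
\end{equation}

\subsection{Transverse coordinates}
The next proposition allows us to replace $n$ by $c$.

\begin{prop}\label{invariants}
Let $f:X\to B$ be a Lagrangian fibration as in the introduction, with transverse coordinates $(u,z)$ at $b$. For every arc $\gamma$, the fixed space of $T_\gamma$ has dimension at least $2(n-c)$. Hence the eigenvalues of $T_\gamma$ have order at most $D_c$.
\end{prop}

\begin{proof}
Let $F$ be the reduced fiber over $b$. We first show that
\begin{equation}\label{b1}
\dim H^1(F,\BQ)\geq 2(n-c).
\end{equation}
The Hamiltonian vector fields of the functions $z_j\circ f$ commute and preserve $f$, since this holds over $B^\circ$. By transversality they are linearly independent at each point of $F$. Their flows define an action of $\BC^{n-c}$ on $F$, all of whose orbits have dimension $n-c$.

Let $H$ be the Zariski closure of the image of $\BC^{n-c}$ in the algebraic group $\mathrm{Aut}^0(F)$. It is connected and commutative. A closed $H$-orbit $A\subset F$ is therefore an abelian variety of dimension at least $n-c$, and the map $H_1(H,\BQ)\to H_1(A,\BQ)$ is surjective.

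Let $\ell\in H^2(F,\BQ)$ be an ample class. The mixed K\"unneth component of its pullback under the action $H\times F\to F$ defines a map
\[
H_1(H,\BQ)\rightarrow H^1(F,\BQ).
\]
Its composition with the restriction to $A$ is given by contraction with $\ell|_A$, which is a nondegenerate form on $H_1(A,\BQ)$. Hence $H^1(F,\BQ)$ surjects onto $H^1(A,\BQ)$. This proves (\ref{b1}).

By properness, there is a neighborhood $U$ of $b$ and a subspace $V\subset H^1(f^{-1}(U),\BQ)$ which restricts isomorphically to $H^1(F,\BQ)$. Choose a coordinate ball in $f^{-1}(U)$ and an $n$-dimensional submanifold $S$ of this ball which meets $F$ in a single point. The classes in $V$ vanish on $S$. After shrinking $U$ and $S$, we may assume that $U$ is connected and that $S\to U$ is finite and surjective. Let $U'\subset U\cap B^\circ$ be a dense Zariski open subset of $U$ over which $S\to U$ is a covering.

Suppose that $\xi\in V$ vanishes on one smooth fiber. Then it vanishes on all smooth fibers over $U$. By the Leray spectral sequence, its restriction to $f^{-1}(U')$ is the pullback of a class $\xi'\in H^1(U',\BQ)$. The pullback of $\xi'$ to a finite covering of $U'$ is zero, so $\xi'=0$. Removing a proper analytic subset from a connected complex manifold induces an injection on $H^1$. Hence $\xi=0$.

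Thus $V$ embeds in the fixed space of $T_\gamma$. If $T_\gamma$ has an eigenvalue of order $d>1$, its characteristic polynomial is divisible by the $d$-th cyclotomic polynomial, and so $\varphi(d)\leq 2n-2(n-c)=2c$.
\end{proof}

\section{The symplectic form near a singular fiber}

\subsection{Overview}
We keep the setting of Section \ref{setting}. A \emph{lift} of an arc $\gamma$ is a pair of holomorphic germs $x(\tau)\in X$ and $t(\tau)\in\Delta$ such that
\[
t(0)=0,\qquad t\not\equiv 0,\qquad f(x(\tau))=\gamma(t(\tau)).
\]
In Sections \ref{sec:component} and \ref{sec:point}, we show that lifts contained in a general slice approach $X_b$ at a rate controlled by $e(\gamma)$. In both cases we bound $\|\alpha_t\|$ from below by integrating over a small part of $Y_t$, and we compare with Lemma \ref{upper}. In Section \ref{sec:degree}, we turn these rates into bounds for multiplicities.

\subsection{Lifts near a component}\label{sec:component}
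Let $\Lambda$ be a component of $X_b$ meeting $X^s$. Around a general point of $\Lambda$, we can choose a polydisc in $X^s$ with coordinates $(v,y)\in\BC^n\times\BC^n$ in which the reduced fiber is $\{y=0\}$. We call it an \emph{adapted chart}.

\begin{prop}\label{nearcomponent}
Let $(v,y)$ be an adapted chart and let $\gamma$ be an arc. For almost every $v_0$, every lift of $\gamma$ of the form $x(\tau)=(v_0,y(\tau))$ satisfies
\[
\ord y\geq e(\gamma)\cdot\ord t.
\]
\end{prop}

\begin{proof}
Let $Y$ be the normalization of the closure of $Y^\ast$ in $X\times\Delta$, restricted over the chart. Let $Y_0\subset Y$ be the reduced divisor $\{t=0\}$. It has pure dimension $n$ and is finite over the $v$-polydisc.

We call a point of $Y_0$ \emph{good} if, near this point, $Y$ and $Y_0$ are nonsingular, the functions $v$ are coordinates on $Y_0$, and the ideal generated by the entries of $y$ is a power of the ideal of $Y_0$. Since $Y$ is normal, the other points lie in an analytic set of dimension less than $n$. We choose $v_0$ outside the image of this set.

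A lift as in the statement factors through $Y$ and passes through a good point. Near that point there are coordinates $(v,s)$ on $Y$ in which
\[
t=s^m,\qquad y=s^k\big(y_0(v)+O(s)\big),
\]
where $k,m\geq 1$ and $y_0$ is nowhere zero. Along the lift we have $\ord y/\ord t=k/m$. So we need to prove that $k/m\geq e(\gamma)$.

We write
\begin{equation}\label{sigma}
\sigma=\sum P_{ij}\,dv_i\wedge dv_j+\sum Q_{ij}\,dy_i\wedge dv_j+\sum R_{ij}\,dy_i\wedge dy_j
\end{equation}
with $P$ and $R$ skew-symmetric. For fixed $s\neq 0$, the map $v\mapsto(v,y(v,s))$ embeds a fixed ball in $Y_t$, and $\sigma$ vanishes on its image. Letting $s\to 0$, we find that $P(v,0)=0$. Since $\sigma$ is nondegenerate, the matrix $Q(v,0)$ is invertible.

The vector field $\frac{s}{m}\,\partial/\partial s$ lifts $t\,\partial/\partial t$ and annihilates $v$. Contracting it with (\ref{sigma}), we obtain on the ball
\[
\alpha_t=s^k\big(\beta+O(s)\big),\qquad \beta=\frac{k}{m}\sum_{i,j}Q_{ij}(v,0)\,y_{0,i}(v)\,dv_j\neq 0.
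\]
As $s\to 0$, the pullback of $\omega$ to the ball converges to the positive form $\omega|_\Lambda$. Restricting the integral (\ref{norm}) to the ball, we get
\[
\|\alpha_t\|_\omega\geq C^{-1}|s|^k=C^{-1}|t|^{k/m}.
\]
Lemma \ref{upper} now gives $k/m\geq e(\gamma)$.
\end{proof}

\subsection{Lifts near a point}\label{sec:point}
At an arbitrary point we have no normal form for the fiber. Instead, we use the fact that a cone of dimension $n+1$ in a symplectic vector space of dimension $2n$ cannot be isotropic.

\begin{prop}\label{nearpoint}
Let $y\in\BC^{2n}$ be coordinates centered at a point $x\in X_b\cap X^s$, and let $\gamma$ be an arc. Assume that, near $x$, the set $f^{-1}(\gamma(\Delta))$ is contained in a linear subspace $V\subset\BC^{2n}$ of dimension $n+c$. For a general $c$-dimensional linear subspace $S\subset V$, every lift of $\gamma$ with $y(0)=0$ and $y(\tau)\in S$ satisfies
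\[
\ord y\geq\frac{e(\gamma)}{2}\cdot\ord t.
\]
\end{prop}

\begin{proof}
Let $\widehat{X}$ be the blow-up of $X$ at $x$. It is projective over $B$, and we choose a K\"ahler form $\widehat{\omega}$ on it as in Section \ref{setting}. Let $\widehat{Y}$ be the normalization of the closure of $Y^\ast$ in $\widehat{X}\times\Delta$, and let $W\subset\widehat{Y}$ be the reduced preimage of the exceptional divisor. If $W$ is empty, there is no lift to consider. Otherwise $W$ has pure dimension $n$, lies in $\{t=0\}$, and is finite over $\BP(V)$.

We now call a point of $W$ \emph{good} if $\widehat{Y}$ and the reduced divisor $\{t=0\}$ are nonsingular there and $W\to\BP(V)$ is an immersion there. The image of the other points has dimension at most $n-1$ in $\BP(V)=\BP^{n+c-1}$. So it is disjoint from $\BP(S)=\BP^{c-1}$ for general $S$.

A lift as in the statement therefore factors through $\widehat{Y}$ and passes through a good point. Near that point there are coordinates $(v,s)\in\BC^n\times\BC$ in which
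\[
t=s^m,\qquad y=s^k\big(y_0(v)+O(s)\big),
\]
where $y_0$ is nowhere zero and $v\mapsto[y_0(v)]\in\BP(V)$ is an immersion. Again $\ord y/\ord t=k/m$ along the lift.

Let $\sigma_x$ be the value of $\sigma$ at $x$, viewed as a bilinear form on $\BC^{2n}$. Contracting $\sigma=\sigma_x+O(|y|)$ with $\frac{s}{m}\,\partial/\partial s$, we obtain
\[
\alpha_t=s^{2k}\big(\beta+O(s)\big),\qquad\beta=\frac{k}{m}\,\sigma_x(y_0,dy_0).
\]
We claim that $\beta$ is not identically zero. Otherwise the equations $\beta=0$ and $d\beta=0$ would say that the vectors
\[
y_0,\quad\frac{\partial y_0}{\partial v_1},\quad\dots,\quad\frac{\partial y_0}{\partial v_n}
\]
span an isotropic subspace for $\sigma_x$. These $n+1$ vectors are linearly independent, since $[y_0]$ is an immersion. This is impossible.

For fixed $s\neq 0$, a ball in the $v$-space is embedded in $Y_t\subset\widehat{X}$. As $s\to 0$, these embeddings converge to an immersion into $\widehat{X}$, so the pullbacks of $\widehat{\omega}$ converge to a positive form. Restricting (\ref{norm}) to the ball gives
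\[
\|\alpha_t\|_{\widehat{\omega}}\geq C^{-1}|s|^{2k}=C^{-1}|t|^{2k/m}.
\]
By Lemma \ref{upper} with $\kappa=\widehat{\omega}$, we conclude that $2k/m\geq e(\gamma)$.
\end{proof}

\subsection{From lifts to multiplicities}\label{sec:degree}
We fix positive integers $a_1,\dots,a_c$ and a positive rational number $\rho$.

\begin{lemma}\label{Loj}
Let $F:(\BC^c,0)\to(\BC^c,0)$ be a finite holomorphic germ. Assume that the following holds for $\lambda$ in a Zariski dense subset of $\BC^c$: if $y(\tau)$ and $t(\tau)\not\equiv 0$ are germs vanishing at $0$ with $F_i(y)=\lambda_it^{a_i}$ for all $i$, then $\ord y\geq\rho\cdot\ord t$. Then
\begin{equation}\label{Lojineq}
|y|\leq C\max_i|F_i(y)|^{\rho/a_i}
\end{equation}
near $0$, and
\[
\deg F\leq\prod_{i=1}^c\frac{a_i}{\rho}.
\]
If equality holds, then $F_i$ has order $a_i/\rho$ for every $i$, and the initial forms of the $F_i$ have no common zero other than $0$.
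\end{lemma}

\begin{proof}
For a coordinate $y_j$, consider the characteristic polynomial
\[
\prod_{y\in F^{-1}(u)}(\zeta-y_j)=\zeta^{\deg F}+\sum_{k\geq 1}g_k(u)\,\zeta^{\deg F-k},
\]
where the points are counted with multiplicity. The $g_k$ are holomorphic. For $\lambda$ as in the statement, the preimages of the points $(\lambda_1t^{a_1},\dots,\lambda_ct^{a_c})$ lie on finitely many curve germs. So the assumption yields
\[
g_k(\lambda_1t^{a_1},\dots,\lambda_ct^{a_c})=O(|t|^{k\rho}).
\]
Give $u_i$ the weight $a_i$. The weighted homogeneous parts of $g_k$ of degree less than $k\rho$ vanish on a Zariski dense set, so they are zero. Hence
\[
|g_k(u)|\leq C\max_i|u_i|^{k\rho/a_i}.
\]
Every root of the polynomial has absolute value at most $2\max_k|g_k(u)|^{1/k}$. This proves (\ref{Lojineq}).

Choose a positive integer $L$ such that all the numbers $l_i=L\rho/a_i$ are integers. Let $J=(F_1^{l_1},\dots,F_c^{l_c})$, and let $\Fm$ be the maximal ideal of $\BC\{y\}$. By the analytic criterion for integral dependence \cite{LT}, the inequality (\ref{Lojineq}) means that $\Fm^L\subset\overline{J}$. Comparing Hilbert--Samuel multiplicities, we get
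\[
\deg F\cdot\prod_il_i=\mult(J)=\mult(\overline{J})\leq\mult(\Fm^L)=L^c.
\]
This is the required bound.

Assume that equality holds. Rees's theorem \cite[Theorem 11.3.1]{HS} says that two nested $\Fm$-primary ideals of $\BC\{y\}$ with the same multiplicity have the same integral closure. So $J\subset\Fm^L$, and $\ord F_i\geq a_i/\rho$. On the other hand, we always have $\deg F\geq\prod_i\ord F_i$, with equality only when the initial forms have no common zero other than $0$. The last assertion follows.
\end{proof}

\begin{thm}\label{weighted}
In the setting of Section \ref{setting}, assume that $B$ is nonsingular. Let $(u,z)\in\BC^c\times\BC^{n-c}$ be coordinates centered at $b$ such that $z\circ f$ is a submersion along $X_b\cap X^s$. Assume that, for $\lambda$ in a Zariski dense subset of $\BC^c$, the map
\[
\gamma_\lambda(t)=(\lambda_1t^{a_1},\dots,\lambda_ct^{a_c},0,\dots,0)
\]
is an arc with $e(\gamma_\lambda)\geq\rho$. Then
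\[
m_\Lambda\leq\prod_{i=1}^c\frac{a_i}{\rho},\qquad\mult_xX_b\leq\prod_{i=1}^c\frac{2a_i}{\rho}
\]
for every component $\Lambda$ of $X_b$ meeting $X^s$ and every point $x\in X_b\cap X^s$.
\end{thm}

\begin{proof}
We may assume that the set of parameters $\lambda$ is countable. Near $X_b\cap X^s$, the subspace $X'=\{z\circ f=0\}$ is nonsingular of dimension $n+c$, and $X_b$ is cut out in $X'$ by the $c$ functions $u_i\circ f$. In particular $X_b$ is Cohen--Macaulay there.

Take an adapted chart $(v,y)$ for $\Lambda$. Almost every $v_0$ satisfies the conclusion of Proposition \ref{nearcomponent} for all the arcs $\gamma_\lambda$ at once. Since $X'$ contains $\Lambda$, the slice
\[
S=X'\cap\{v=v_0\}
\]
is nonsingular of dimension $c$ at $(v_0,0)$. In the chart, $X_b$ is finite over the $v$-polydisc and Cohen--Macaulay, hence flat of degree $m_\Lambda$. Therefore the germ $u\circ f|_S$ is finite of degree $m_\Lambda$. Lemma \ref{Loj} gives the first bound.

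Next, choose coordinates centered at $x$ in which $X'$ is a linear subspace $V$. Almost every $c$-dimensional subspace $S\subset V$ satisfies the conclusion of Proposition \ref{nearpoint} for all the arcs $\gamma_\lambda$. For general $S$, its $n$ linear equations generate a reduction of the maximal ideal of the Cohen--Macaulay ring $\CO_{X_b,x}$. So the germ $u\circ f|_S$ is finite of degree $\mult_xX_b$. Lemma \ref{Loj}, with $\rho/2$ in place of $\rho$, gives the second bound.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{mono}}
We return to a Lagrangian fibration as in the introduction.

\begin{proof}[Proof of Theorem \ref{mono}]
By properness, $z\circ f$ is a submersion over a neighborhood of $b$. By Sard's theorem, almost every point of $\{z=0\}$ is a regular value of
\[
f^{-1}\{z=0\}\rightarrow\{z=0\},
\]
and hence of $f$. So the discriminant meets $\{z=0\}$ in a proper analytic subset, and $\gamma_\lambda(t)=(t\lambda,0)$ is an arc for general $\lambda$.

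By Proposition \ref{exponent} we have $e(\gamma_\lambda)\geq 1/d$. The bounds follow from Theorem \ref{weighted} with $a_i=1$ and $\rho=1/d$. If $d=1$, then $X_b$ is generically reduced and Cohen--Macaulay, so it is reduced. The last assertion is Proposition \ref{invariants}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Near a nonsingular point of $Z$, choose coordinates $(u,z)$ with $Z=\{u=0\}$. Consider the set of points $b\in Z$ such that $z\circ f$ has a critical point on $X_b$. It is closed by properness, and it has measure zero by Sard's theorem. At every other point of $Z$, the translated coordinates are transverse, and Theorem \ref{mono} applies with $d=D_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
We use the slices in the proof of Theorem \ref{weighted}, with $c=n$, $a_i=1$, and $\rho=1/D_n$. A slice $\{v=v_0\}$ in an adapted chart proves (i). The statement (ii) holds because each branch at $x$ contributes at least $1$ to $\mult_xX_b$.

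Let $J$ be the ideal of $X_b$ restricted to a slice, and let $\Fm$ be the maximal ideal of the slice. For almost every slice $\{v=v_0\}$, the inequality (\ref{Lojineq}) gives $\Fm^{D_n}\subset\overline{J}$. By the Brian\c{c}on--Skoda theorem \cite[Chapter 13]{HS}, we have
\[
\Fm^{nD_n}\subset\overline{J^n}\subset J.
\]
So a product of $nD_n$ nilpotent local sections of $\CO_{X_b}$ vanishes on almost every slice. As $X_b$ is finite and flat over the $v$-polydisc, the product vanishes in every adapted chart. Since $X_b$ has no embedded components, this proves (iii).

Finally, on almost every linear slice through a point $x\in X_b$, we have $\Fm^{2D_n}\subset\overline{J}$. Hence the log canonical threshold of $J$ is at least that of $\Fm^{2D_n}$, which is $n/(2D_n)$. Restriction to a submanifold does not increase the threshold \cite[Section 9.5]{La}, and (iv) follows.
\end{proof}

\begin{rmk}\label{CY}
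Theorem \ref{main} fails if we only assume that the canonical bundle is trivial. Let $\xi$ be a point of order $k\geq 2$ on an elliptic curve $E$, and let $\zeta$ be a primitive $k$-th root of unity. The dihedral group of order $2k$ acts on $E\times\BC^2$ by
\[
(p,y_1,y_2)\mapsto(p+\xi,\zeta y_1,\zeta^{-1}y_2),\qquad(p,y_1,y_2)\mapsto(-p,y_2,y_1).
\]
This action preserves the volume form, and the rotations act freely. So the quotient is singular only along disjoint curves of $A_1$ singularities. Blowing them up gives a nonsingular threefold with trivial canonical bundle. The functions $y_1y_2$ and $y_1^k+y_2^k$ define a flat projective genus one fibration of this threefold over $\BC^2$. The image of $E\times\{0\}$ has multiplicity $2k$ in the central fiber.
\end{rmk}

\section{Hitchin systems and singular symplectic varieties}

\subsection{Overview}
In this section we prove Theorem \ref{conical} and its corollaries in three steps:
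\begin{enumerate}
\item[1.] We compute the exponent of a $\BC^\ast$-orbit and deduce the bounds (\ref{conicalbound}).
\item[2.] We characterize the equality case by deformation to the normal cone.
\item[3.] We specialize to moduli spaces of Higgs bundles.
\end{enumerate}

In Steps 1 and 2, we work in the setting of Section \ref{setting} with $B=\BC^n$ and $b=0$. We assume that $X$ is an irreducible quasi-projective variety with a $\BC^\ast$-action, that $f$ and $\sigma$ are algebraic with positive weights $a_1,\dots,a_n$ and $w$, and that $X^s$ and $B^\circ$ are invariant. We also assume that $X_0\cap X^s$ is Lagrangian. When $X=X^s$, this is automatic by \cite{Ma1}.

\subsection{Step 1: the upper bounds}

\begin{prop}\label{step1}
The bounds (\ref{conicalbound}) hold for the components of $X_0$ meeting $X^s$ and for the points of $X_0\cap X^s$. If $X=X^s$, they hold for all fibers.
\end{prop}

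\begin{proof}
For $\lambda\in B^\circ\smallsetminus\{0\}$, the orbit $\gamma_\lambda(t)=t\cdot\lambda$ is an arc. The action identifies $Y_t$ with $X_\lambda$, and under this identification $\alpha_t=t^w\alpha_1$. Hence $e(\gamma_\lambda)=w$. The first assertion follows from Theorem \ref{weighted} with $c=n$ and $\rho=w$.

Now assume that $X=X^s$. For $x\in X_0$, let $v$ be $n$ general linear functions in a chart at $x$. The germ of $(v,f)$ at $x$ is finite of degree $\mult_xX_0$. At a nearby point $x'$, its local degree is at most this number and at least $\mult_{x'}X_{f(x')}$. So
\begin{equation}\label{semicont}
\mult_{x'}X_{f(x')}\leq\mult_xX_0
\end{equation}
for $x'$ near $x$. The left-hand side is constant on $\BC^\ast$-orbits, and every orbit has a limit in $X_0$ as $t\to 0$. This proves the second bound for all fibers.

Let $\Lambda'$ be a component of any fiber. The closure of
\[
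\{(t\cdot x',t):x'\in\Lambda',\ t\in\BC^\ast\}\subset X\times\BC
\]
is irreducible of dimension $n+1$ and proper over $\BC$. So its fiber over $0$ contains a component $\Lambda$ of $X_0$. A general point $x\in\Lambda$ is then a limit of points of the varieties $t\cdot\Lambda'$, and (\ref{semicont}) gives $m_{\Lambda'}\leq m_\Lambda$.
\end{proof}

\subsection{Step 2: the equality case}

\begin{prop}\label{step2}
A component $\Lambda$ of $X_0$ meeting $X^s$ has multiplicity $\prod_i(a_i/w)$ if and only if it is fixed pointwise by $\BC^\ast$. There is at most one such component.
\end{prop}

\begin{proof}
Assume that $\Lambda$ is fixed pointwise, and linearize the action at a general point $x\in\Lambda$. The weight $0$ occurs at least $n$ times in $T_xX$, and $\sigma$ pairs it perfectly with the weight $w$. So there is an adapted chart $(v,y)$ in which $v$ has weight $0$ and $y$ has weight $w$. Then $f_i(0,y)$ is a homogeneous polynomial of degree $a_i/w$, and B\'ezout's theorem gives $m_\Lambda=\prod_i(a_i/w)$.

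Moreover, the rational map $x'\mapsto\lim_{t\to 0}t\cdot x'$ on $X$ is given in this chart by $(v,y)\mapsto(v,0)$. Since $X$ is irreducible, $\Lambda$ is the closure of its image. This proves uniqueness.

Conversely, assume that $m_\Lambda=\prod_i(a_i/w)$. The equality case of Lemma \ref{Loj} applies to almost every slice in an adapted chart. It shows that $f_i$ vanishes to order $a_i/w$ along $\Lambda$, and that the initial forms of the $f_i$ define a dominant map from the normal bundle to $\BC^n$.

Let $U\subset X^s$ be the invariant open set obtained by removing the singular locus of $\Lambda$ and the other components of $X_0$. Let $\CD\to\BC$ be the deformation of $U$ to the normal bundle of $\Lambda\cap U$, pulled back by $t\mapsto t^w$. It is nonsingular, its fiber $\CD_0$ is the normal bundle, and $\CD\smallsetminus\CD_0=U\times\BC^\ast$. An adapted chart gives coordinates $(v,\tilde{y},t)$ on $\CD$ with $y=t^w\tilde{y}$. Consider the morphism
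\[
\Phi:\CD\smallsetminus\CD_0\rightarrow X,\qquad\Phi(x,t)=t^{-1}\cdot x.
\]
The functions $f_i\circ\Phi=t^{-a_i}f_i$ are regular on $\CD$, and they restrict on $\CD_0$ to the initial forms. Since $f$ is proper, $\Phi$ extends over the generic point of $\CD_0$. We obtain a rational map
\[
\Phi_0:\CD_0\dashrightarrow X.
\]
Its image meets $X^s$, because $f\circ\Phi_0$ is dominant.

On the fiber $\CD_t$ with $t\neq 0$, we have $\Phi^\ast\sigma=t^{-w}\sigma$. We expand $\sigma$ as in (\ref{sigma}). Since $\Lambda$ is Lagrangian, $P(v,0)=0$ and $Q(v,0)$ is invertible. Letting $t\to 0$, we find
\[
\Phi_0^\ast\sigma=\sum Q_{ij}(v,0)\,d\tilde{y}_i\wedge dv_j+\sum\frac{\partial P_{ij}}{\partial y_k}(v,0)\,\tilde{y}_k\,dv_i\wedge dv_j.
\]
This form is nondegenerate, so $\Phi_0$ is generically finite.

Finally, the action $\lambda\star(x,t)=(\lambda\cdot x,\lambda t)$ of $\BC^\ast$ leaves $\Phi$ invariant. It extends to $\CD$, since $\Lambda$ is invariant, and on $\CD_0$ it covers the given action on $\Lambda\cap U$. The generically finite map $\Phi_0$ is constant on its orbits, which are connected. Hence the action on $\CD_0$ is trivial, and so is the action on $\Lambda$.
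\end{proof}

Propositions \ref{step1} and \ref{step2} together prove Theorem \ref{conical}.

\subsection{Step 3: moduli of Higgs bundles}

\begin{proof}[Proof of Corollary \ref{Higgs}]
Let $X$ be the moduli space and let $X^s$ be the regularly stable locus, which is nonsingular and symplectic. We use the following standard facts \cite{Fa, Gi, DP}. The variety $X$ is irreducible and quasi-projective, and the Hitchin map is proper. Its general fiber is a Lagrangian abelian variety contained in $X^s$. The nilpotent cone is Lagrangian in $X^s$. So the assumptions of Steps 1 and 2 hold for the action which scales the Higgs field.

For this action we have $w=1$. The summand $H^0(C,K_C^{d_j})$ of the Hitchin base has weight $d_j$, and it has dimension $(2d_j-1)(g-1)$ when $d_j\geq 2$. The Higgs bundles with zero Higgs field form a component of the nilpotent cone which meets $X^s$ and is fixed pointwise. We conclude by Propositions \ref{step1} and \ref{step2}.
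\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
Scaling the fibers of $T^\ast E$ makes $\pi_n$ a conical Lagrangian fibration with
\[
w=1,\qquad(a_1,\dots,a_n)=(|\Gamma|,2|\Gamma|,\dots,n|\Gamma|).
\]
Let $C_0\subset M_1$ be the strict transform of the image of the zero section. It is a nonsingular projective curve fixed pointwise by $\BC^\ast$. So $C_0^{[n]}\subset M_1^{[n]}$ is an $n$-dimensional subvariety of the central fiber which is fixed pointwise. By Theorem \ref{conical}, it has multiplicity $|\Gamma|^nn!$, and no component of any fiber has larger multiplicity.

The case $|\Gamma|=6$ and Theorem \ref{main} give the bounds for $\mu_n$. The limit follows from Stirling's formula and the estimate $D_n=O(n\log\log n)$, which is a consequence of the classical bound $d/\varphi(d)=O(\log\log d)$.
\end{proof}

\subsection{Application: quotient singularities of the base}\label{singular}
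The results of Sections \ref{setting}--1.3 and Proposition \ref{nearcomponent} do not require $B$ to be nonsingular. We use this to bound the singularities of the base.

Let $X$ have symplectic singularities in the sense of \cite{Be}. This means that $X$ is normal and that its nonsingular locus carries a symplectic form which extends holomorphically to a resolution. Let $f:X\to B$ be as in Section \ref{setting}, with $X^s$ the nonsingular locus.

\begin{thm}\label{quotient}
Assume that $X_b$ meets $X^s$ and that $(B,b)\simeq(\BC^n/G,0)$, where $G\subset\mathrm{GL}_n(\BC)$ is a finite group without pseudo-reflections. Then the following statements hold:
\begin{enumerate}
\item[(i)] Every eigenvalue of every element of $G$ has order at most $D_n$. In particular, for each $n$ only finitely many groups $G$ occur, up to conjugation.
\item[(ii)] For every component of $X_b$ meeting $X^s$, almost every slice $\{v=v_0\}$ in an adapted chart maps to $(B,b)$ with degree at most $|G|\cdot D_n^n$.
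\end{enumerate}
\end{thm}

\begin{proof}
The quotient map $q:(\BC^n,0)\to(B,b)$ is a covering outside a subset of codimension at least $2$. In a small adapted chart, all fibers of $f$ have dimension $n$. So the preimage of this subset has codimension at least $2$ in the chart, and its complement is simply connected. By Hartogs's theorem, $f$ lifts to a holomorphic map $\tilde{f}$ from the chart to $\BC^n$. The germs $F=\tilde{f}(v_0,\cdot)$ are finite.

Suppose that an element of $G$ has an eigenvalue of order $k$. After replacing it by a power and diagonalizing, we may assume that its eigenvalues are $\exp(2\pi i\theta_j)$ with $0<\theta_j\leq 1$ and $\theta_1=1/k$. The map
\[
\gamma(t)=q(\lambda_1t^{\theta_1},\dots,\lambda_nt^{\theta_n})
\]
is single-valued, and it is an arc for general $\lambda$. Since $F$ is finite and surjective, there is a lift of $\gamma$ in the slice $\{v=v_0\}$ with $F_1(y)=\lambda_1t^{1/k}$. For almost every $v_0$, Proposition \ref{nearcomponent} and (\ref{Dn}) yield
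\[
\frac{\ord t}{D_n}\leq\ord y\leq\ord F_1(y)=\frac{\ord t}{k}.
\]
Hence $k\leq D_n$.

It follows that the traces of the elements of $G$ lie in a finite set depending only on $n$. We conclude by Burnside's argument. The trace form is nondegenerate on the semisimple algebra spanned by $G$. So an element of $G$ is determined by the traces of its products with at most $n^2$ fixed elements of $G$. This bounds $|G|$ in terms of $n$, and proves (i).

For (ii), we apply Proposition \ref{nearcomponent} and (\ref{Dn}) to the arcs $t\mapsto q(t\lambda)$, for $\lambda$ in a countable Zariski dense set. Lemma \ref{Loj} gives $\deg F\leq D_n^n$ for almost every $v_0$, and $q$ has degree $|G|$.
\end{proof}

\end{document}
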